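\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\qp}{\Q_p}
\newcommand{\qpb}{\overline\Q_p}
\newcommand{\fq}{\F_q}
\newcommand{\fpb}{\overline\F_p}
\newcommand{\OO}{\mathcal O}
\newcommand{\RR}{\mathcal R}
\newcommand{\Rext}{\mathcal R_{\mathit{ext}}}
\newcommand{\TT}{\mathcal T}
\newcommand{\pp}{\mathfrak p}
\newcommand{\qq}{\mathfrak q}
\newcommand{\II}{\mathfrak I}
\newcommand{\rb}{\overline\rho}
\newcommand{\dual}{^\vee}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\JH}{JH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Sym}{Sym}

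\theoremstyle{plain}
\newtheorem{lm}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{coroll}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[equation]{Definition}
\newtheorem{rk}[equation]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Weights of tame Galois representations]{On the weights of tame $n$-dimensional Galois representations without genericity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a criterion for a Serre weight of $\GL_n$ to be modular on a definite unitary group when the local Galois representation is a sum of characters. It asks that one coefficient in the product of the character of the weight with a Weyl denominator be non-zero. It applies to every $p$-adic field and involves no genericity hypothesis. Over unramified fields we also extend Herzig's recipe to all Serre weights, using tilting modules. We show that the extended recipe gives the weight set of Bhatt, Gee, and Kisin, and that it always has the closure property conjectured by Gee.
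\end{abstract}

\maketitle

\section{Introduction}

The weight in Serre's Conjecture is read off from the restriction of a two-dimensional mod~$p$ Galois representation to inertia at~$p$. For an $n$-dimensional representation whose inertial restriction $\tau$ is tame, Herzig~\cite{He} proposed a recipe in terms of the finite group $\GL_n(\F_p)$: reduce a Deligne--Lusztig representation $V(\tau)$ modulo~$p$ and apply an operator $\RR$ to its Jordan--H\"older constituents. The recipe concerns regular Serre weights only, and the remaining weights were left open for $n>2$.

Most later progress for general~$n$ has been made on definite unitary groups and for generic~$\tau$. Le, Le Hung, and Levin~\cite{LLL} eliminated the weights that are not predicted and proved that the ``obvious'' ones are modular. Together with Morra~\cite{LLLM} they proved the conjecture for $\tau$ avoiding the zeroes of an inexplicit polynomial. Conjectures for all~$\tau$ and all weights were made by Gee, Herzig, and Savitt~\cite{GHS}, in terms of crystalline lifts, and by Bhatt, Gee, and Kisin~\cite{BGK}, in terms of an explicit set that we denote by $W^\uparrow(\tau)$ (def.~\ref{df:up}). The latter authors prove that $W^\uparrow(\tau)$ is always an upper bound.

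Our main result is a lower bound. Let $K/\qp$ be a finite extension with ramification index~$e$ and residue field $\fq$, $q=p^f$. Let $X=\Z^n$ be the character group of the diagonal torus, let $\eta=(n-1,\dots,1,0)$, and put
\[
 \Delta=\sum_{\sigma\in S_n}\sgn(\sigma)[\sigma\eta],\qquad
 \Delta_K=\prod_{j=0}^{f-1}\big(\Delta^{(j)}\big)^e
\]
in $\Z[X]$, where $[y]^{(j)}=[p^jy]$. A representation $V$ of $\GL_n(\fq)$ over $\fpb$ has a character $\ch V\in\Z[X/(q-1)X]$, obtained by restricting to the diagonal torus. For $a\in X$ let
\[
 m_K(a,V)=\text{the coefficient of $[a]$ in }\ch V\cdot\Delta_K\in\Z[X/(q-1)X].
\]
Let $\omega_K$ be the fundamental character of~$K$ of niveau~1.

\begin{thm}\label{thm:main}
Suppose that $\bar r$ is a global mod~$p$ Galois representation as in~\S\ref{sub:patching}. Suppose that at each place $v\mid p$, with completion $K_v$, it is a direct sum of characters, with inertial restriction $\bigoplus_i\omega_{K_v}^{a_{v,i}}$. If $F_v$ are Serre weights such that $m_{K_v}(a_v,F_v)\ne0$ for all~$v$, then $\bar r$ is modular of weight $\bigotimes_vF_v$.
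\end{thm}

The hypotheses of \S\ref{sub:patching} are those of the Taylor--Wiles method at minimal level, together with the existence of a potentially diagonalisable automorphic lift. The fields $K_v$ may be ramified, the characters may coincide, and the weights may lie in any alcove or on any wall. For tame representations of higher niveau we obtain a similar criterion after an unramified base change (prop.~\ref{prop:bc}).

Our second result expresses the upper bound in the form of Herzig's recipe. Using tilting modules we define a multi-valued operator $\Rext$ on the set of all Serre weights (def.~\ref{df:rext}). It is independent of~$\tau$, and $\RR(F)\in\Rext(F)$ for regular~$F$.

\begin{thm}\label{thm:recipe}
Suppose that $K/\qp$ is unramified, and that $\tau:I_K\to\GL_n(\fpb)$ is tame and extends to~$G_K$. For all $p$ and~$n$:
\begin{enumerate}
\item $W^\uparrow(\tau)=\Rext(\JH(\overline{V(\tau)}))$.
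\item If $\lambda_0,\dots,\lambda_{f-1}$ are restricted weights and $W^\uparrow(\tau)$ contains a constituent of $\bigotimes_jW(\lambda_j)^{(j)}$, then it contains $\bigotimes_jF(\lambda_j)^{(j)}$.
\end{enumerate}
\end{thm}

For $n=2$, part~(1) recovers the comparison with the conjecture of Buzzard, Diamond, and Jarvis in \cite[\S11]{He}. Part~(2) is the closure property conjectured by Gee, which is verified in \cite[\S9]{He} for weights deep in their alcove.

The two bounds meet under an explicit condition. Call $a\in X$ \emph{$n$-generic} if for all $i\ne l$, each of the $f$ digits in base~$p$ of the least non-negative residue of $a_i-a_l$ modulo $q-1$ lies in $[n,p-1-n]$.

\begin{coroll}\label{cor:generic}
In the situation of thm.~\ref{thm:main}, suppose that each $K_v$ is unramified and each $a_v$ is $n$-generic. Suppose that Lusztig's character formula holds for the restricted weights of $\GL_n$, as it does for $p$ large relative to~$n$. Then $\bar r$ is modular of weight $\bigotimes_vF_v$ if and only if $F_v\in W^\uparrow(\bar r|_{I_{K_v}})$ for all~$v$.
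\end{coroll}

These results fall short of the full conjecture of~\cite{GHS} and~\cite{BGK}. Theorem~\ref{thm:main} treats higher niveau only after base change, and its condition is sufficient but not necessary (rk.~\ref{rk:notsharp}). We also prove nothing about the cohomology of congruence subgroups of $\SL_n(\Z)$, which is the setting of~\cite{He}.

The proof of thm.~\ref{thm:main} needs no model for the crystalline deformation rings and no knowledge of their irreducible components. The diagonal torus centralises a sum of characters, so it acts on these rings. Each component of a special fibre therefore has an equivariant multiplicity along the fixed locus. We show that for the reduction of a characteristic zero component this multiplicity is a signed count of the families of split crystalline lifts that it contains. A component containing such a family is automorphic, by the work of Barnet-Lamb, Gee, Geraghty, and Taylor~\cite{BLGGT}. All other components contribute zero, whether they are automorphic or not. The Weyl character formula then identifies the result with $m_K(a,-)$.

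Section~\ref{sec:sat} collects what we need about linkage and tilting modules. The two parts of thm.~\ref{thm:recipe} are proved in sections~\ref{sec:recipe} and~\ref{sec:gee}. Section~\ref{sec:mult} contains the local calculation of equivariant multiplicities, and section~\ref{sec:mod} deduces the results on modularity. We return to the case $n=2$ in section~\ref{sec:hilb}.

\subsection{Acknowledgements}
Torus fixed points of local models play a central role in~\cite{LLLM}. Equivariant localisation was used to study Breuil--M\'ezard cycles by Feng and Le Hung~\cite{FL} and by Bartlett~\cite{Ba}, on subvarieties of affine flag varieties and affine Grassmannians. We take the idea from these papers and apply it to the deformation rings themselves. The positivity that underlies thm.~\ref{thm:recipe}(1) is due to Sobaje~\cite{So}. The exchange of a weight for its Frobenius twist in the proof of thm.~\ref{thm:recipe}(2) comes from \cite[\S9]{He}.

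\section{Notation}

We assume $n>1$. Let $T\subseteq\GL_n$ be the diagonal torus, $X=\Z^n$ its character group with standard basis $\epsilon_i$, $R\supseteq R^+$ the roots and the positive roots, and $W=S_n$, with longest element~$w_0$. We write $X_+$ for the dominant weights, $X_1$ for the $p$-restricted ones, and $y^+$ for the dominant element of the orbit~$Wy$.

For $\lambda\in X_+$ let $W(\lambda)$, $F(\lambda)$ and $T(\lambda)$ be the dual Weyl module, the simple module and the indecomposable tilting module of highest weight~$\lambda$ over~$\fpb$~\cite{Ja}. A superscript $(j)$ denotes the $j$-th Frobenius twist. The modules $W(\lambda)$ and $T(\lambda)$ have the same set of weights, denoted $\Pi(\lambda)$. It is $W$-stable and has unbroken root strings.

Let $\Gamma=\GL_n(\fq)$. A \emph{Serre weight} is an irreducible representation of~$\Gamma$ over~$\fpb$. For a tuple $\lambda=(\lambda_0,\dots,\lambda_{f-1})\in X_+^f$ put
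\[
 W(\lambda)=\bigotimes_jW(\lambda_j)^{(j)},\qquad F(\lambda)=\bigotimes_jF(\lambda_j)^{(j)}.
\]
The Serre weights are the $F(\lambda)$ with $\lambda\in X_1^f$. Two tuples give the same Serre weight precisely when they differ by central weights $\zeta_j$ with $\sum p^j\zeta_j\in(q-1)X$. All our constructions are unaffected by such a change.

Let $K_d/K$ be the unramified extension of degree~$d$. For $w\in W$, $y\in X$ and any~$d$ with $w^d=1$, define the tame inertial representation
\[
 \tau(w,y)=\bigoplus_{i=1}^n\omega_{K_d}^{b_i},\qquad b=\sum_{k=0}^{d-1}q^kw^{-k}y.
\]
This agrees with \cite[\S6]{He}. For every $\varepsilon\in X$,
\begin{equation}\label{eq:shift}
 \tau(w,y+q\varepsilon)\cong\tau(w,y+w\varepsilon).
\end{equation}

The cyclotomic character has Hodge--Tate weight~$+1$. An embedding $\kappa:K\to\qpb$ induces $x\mapsto x^{p^{j(\kappa)}}$ on $\fq\subseteq\fpb$, for a unique $0\le j(\kappa)<f$. A crystalline character with weights $(h_\kappa)$ reduces on inertia to $\omega_K^{\sum_\kappa p^{j(\kappa)}h_\kappa}$.

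\section{Representations of $\GL_n$ in characteristic $p$}\label{sec:sat}

\subsection{Linkage and saturated sets}
For $\alpha\in R$ and $m\in\Z$ put
\[
 s_{\alpha,m}(y)=y-(\langle y,\alpha\dual\rangle-mp)\alpha.
\]
Write $y\uparrow\mu$ if there is a chain $\mu=y_0\ge y_1\ge\dots\ge y_r=y$ in which each term is obtained from the previous one by such a reflection. This is the usual linkage order shifted by~$\eta$. Thus the strong linkage principle says that $\lambda'+\eta\uparrow\lambda+\eta$ whenever $F(\lambda')$ is a constituent of the algebraic representation~$W(\lambda)$.

\begin{df}
For $\mu\in X_+$ let $\Omega(\mu)=\{y\in X:y^+\uparrow\mu\}$. A subset $\Sigma\subseteq X$ is \emph{saturated} if $s_{\alpha,m}(y)\in\Sigma$ whenever $y\in\Sigma$, $\alpha\in R$ and $0\le mp\le\langle y,\alpha\dual\rangle$.
\end{df}

Taking $m=0$ shows that saturated sets are $W$-stable.

\begin{lm}\label{lm:smallest}
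$\Omega(\mu)$ is the smallest saturated set containing~$\mu$.
\end{lm}

\begin{proof}
If $y$ is dominant and $0<mp<\langle y,\alpha\dual\rangle$, then $(s_{\alpha,m}y)^+\uparrow y$ by \cite[II.6.9]{Ja}. In the two cases of equality this is trivial. Hence $\Omega(\mu)$ is saturated.

Conversely, if $y\uparrow\mu$ are both dominant, a theorem of Ye and Wang says that the chain joining them can be chosen inside $X_+$; see \cite[app.~A]{GHS}, and also \cite[\S2]{BGK}. In a step $y_{i+1}=s_{\alpha,m}y_i\le y_i$ of such a chain, with $\alpha>0$, we have $mp=\frac12\langle y_i+y_{i+1},\alpha\dual\rangle$. Therefore $0\le mp\le\langle y_i,\alpha\dual\rangle$, and $y$ lies in every saturated set containing~$\mu$.
\end{proof}

\begin{lm}\label{lm:sums}
Suppose that $\mu,\nu\in X_+$.
\begin{enumerate}
\item $\Omega(\mu)+\Pi(\nu)$ is saturated.
\item $\Omega(\mu)+p\Pi(\nu)=\Omega(\mu+p\nu)$.
\end{enumerate}
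\end{lm}

\begin{proof}
Throughout, $\varepsilon\in\Pi(\nu)$, $a=\langle y,\alpha\dual\rangle$ and $b=\langle\varepsilon,\alpha\dual\rangle$.

(1) Let $y\in\Omega(\mu)$ and $0\le mp\le a+b$. If $mp\le a$, write
\[
 s_{\alpha,m}(y+\varepsilon)=s_{\alpha,m}y+s_{\alpha,0}\varepsilon.
\]
Otherwise $i=a+b-mp$ lies in $[0,b]$, and $s_{\alpha,m}(y+\varepsilon)=y+(\varepsilon-i\alpha)$.

(2) Let $y\in\Omega(\mu)$ and $0\le mp\le a+pb$. Then
\[
 s_{\alpha,m}(y+p\varepsilon)=
 \begin{cases}
 s_{\alpha,0}y+p(\varepsilon-(b-m)\alpha)&\text{if }m\le b,\\
 s_{\alpha,m-b}y+p\varepsilon&\text{if }m>b,
 \end{cases}
\]
and in the second case $0<(m-b)p\le a$. So the left-hand side of~(2) is saturated. By lemma~\ref{lm:smallest} it contains the right-hand side.

For the other inclusion let $\Sigma$ be the set of $y\in X$ with $y+p\Pi(\nu)\subseteq\Omega(\mu+p\nu)$. If $y\in\Sigma$ and $0\le mp\le a$, then
\[
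 s_{\alpha,m}y+p\varepsilon=
 \begin{cases}
 s_{\alpha,m+b}(y+p\varepsilon)&\text{if }b\ge0,\\
 s_{\alpha,m}(y+ps_{\alpha,0}\varepsilon)&\text{if }b<0.
 \end{cases}
\]
Both reflections are of the permitted kind, so $\Sigma$ is saturated.

It remains to see that $\mu\in\Sigma$. We show $\mu+p\varepsilon\in\Omega(\mu+p\nu)$ by descending induction on~$\varepsilon$. If $\varepsilon\ne\nu$, there is a simple root~$\alpha$ such that $\varepsilon$ is not the top of its $\alpha$-string. Thus $\varepsilon=\varepsilon'-i\alpha$ with $\varepsilon'\in\Pi(\nu)$ and $0<i\le\langle\varepsilon',\alpha\dual\rangle$. Then $\mu+p\varepsilon=s_{\alpha,0}s_{\alpha,i}(\mu+p\varepsilon')$, and $ip\le\langle\mu+p\varepsilon',\alpha\dual\rangle$ because $\mu$ is dominant.
\end{proof}

\subsection{Tilting modules}

\begin{thm}[Sobaje \cite{So}]\label{thm:sobaje}
Suppose that $\mu\in X_1$. The quotient
\[
 \ch T((p-1)\eta+\mu)\big/\ch W((p-1)\eta)
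\]
lies in $\Z[X]^W$. Its coefficients are non-negative, and its support is exactly $\Omega(\mu)$.
\end{thm}

For $\lambda\in X_1^f$ write $\lambda_j+\eta=\mu_j+p\nu_j$ with $\mu_j\in X_1$ and $\nu_j\in X_+$. We may take all $\nu_j=0$ when $F(\lambda)$ is regular. Define
\[
 P(\lambda)=\bigotimes_j\Big(T((p-1)\eta+\mu_j)\otimes T(\nu_j)^{(1)}\Big)^{(j)}.
\]
For any $\lambda\in X_+^f$ put
\[
 \Omega_\lambda=\sum_jp^j\,\Omega(\lambda_j+\eta).
\]
Let $\St=W((q-1)\eta)$, the Steinberg representation of~$\Gamma$.

\begin{prop}\label{prop:P}
The module $P(\lambda)$ is projective over $\fpb[\Gamma]$, and
\[
 \ch P(\lambda)=\ch\St\cdot\sum_yt_\lambda(y)[y],
\]
where $t_\lambda$ is non-negative, $W$-invariant, and has support $\Omega_\lambda$.
\end{prop}

\begin{proof}
The module $T((p-1)\eta+\mu_j)$ is a summand of $W((p-1)\eta)\otimes T(\mu_j)$. Hence $P(\lambda)$ is a summand of the tensor product of the projective module $\St$ with another module. The formula follows from thm.~\ref{thm:sobaje} and lemma~\ref{lm:sums}(2), as no cancellation is possible.
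\end{proof}

\section{A recipe for all Serre weights}\label{sec:recipe}

In this section and the next, $K/\qp$ is unramified.

\begin{df}\label{df:up}
For $\lambda\in X_+^f$ let $\TT(\lambda)$ be the set of isomorphism classes of the $\tau(w,y)$ with $w\in W$ and $y\in\Omega_\lambda$. Let
\[
 W^\uparrow(\tau)=\{F(\lambda):\lambda\in X_1^f,\ \tau\in\TT(\lambda)\}.
\]
\end{df}

This is the set $W^{\mathrm{explicit}}$ of~\cite{BGK} for the restriction of scalars of $\GL_n$, in our normalisation. There one has a Weyl group element for each embedding; all but one of them can be absorbed into the $W$-stable sets $\Omega(\lambda_j+\eta)$.

\begin{thm}[Bhatt--Gee--Kisin \cite{BGK}]\label{thm:bgk}
If $\rb:G_K\to\GL_n(\fpb)$ has a crystalline lift with Hodge--Tate weights $(\lambda_j+\eta)_j$, then $\rb^{ss}|_{I_K}\in\TT(\lambda)$.
\end{thm}

\subsection{The operator $\Rext$}

\begin{df}\label{df:rext}
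For a Serre weight $F$ let
\[
 \Rext(F)=\{F(\lambda):\lambda\in X_1^f,\ \Hom_\Gamma(P(\lambda),F)\ne0\}.
\]
For a set of Serre weights we take the union.
\end{df}

\begin{rk}
Suppose that $F=F(\xi)$ is regular. Herzig's operator is given by $\RR(F)=F(\lambda)$, where $\lambda_j=w_0(\xi_j-(p-1)\eta)-\eta$. The $j$-th factor of $P(\lambda)$ is then the tilting module of highest weight $w_0\xi_j+(p-1)\sum_{R^+}\alpha$, which has $F(\xi_j)$ as a quotient~\cite{Pi}. Hence $\RR(F)\in\Rext(F)$.
\end{rk}

\subsection{Deligne--Lusztig representations}
Let $R_w(y)$ be the Deligne--Lusztig character of~$\Gamma$ attached to $(w,y)$, with the sign that makes its degree positive. We use the following facts. The first three are in \cite[\S4, \S6, and (3.2) of the appendix]{He}.

\begin{enumerate}
\item[(a)] The inner product $\langle R_{w'}(y'),R_w(y)\rangle$ is non-negative. It is positive if and only if $(w',y')=(\sigma w\sigma^{-1},\sigma(y+(q-w)\nu))$ for some $\sigma\in W$ and $\nu\in X$.
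\item[(b)] Every tame $\tau$ that extends to $G_K$ is $\tau(w,a)$ for a \emph{good} (maximally split) pair $(w,a)$, and $V(\tau)=R_w(a)$ is a genuine representation. Every pair $(1,a)$ is good.
\item[(c)] (Humphreys' formula.) If $t:X\to\Z$ is $W$-invariant with finite support, then the Steinberg character times the Brauer character of $\sum t(y)[y]$ equals $\frac1{n!}\sum_{w,y}t(y)R_w(y)$.
\item[(d)] Every irreducible character that occurs in $R_w(y)$ occurs in $V(\tau(w,y))$.
\end{enumerate}

For (d), recall from~\cite{LS} that the irreducible characters of~$\Gamma$ belonging to a semisimple class~$s$ of the dual group are indexed by the irreducible characters $\phi$ of a product of symmetric groups, the rational Weyl group of the centraliser of~$s$. The multiplicity of such a character in the Deligne--Lusztig character of a torus of type~$u$ is $\pm\phi(u)$. The maximally split torus has type $u=1$, and $\phi(1)\ne0$.

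The following proposition contains thm.~\ref{thm:recipe}(1).

\begin{prop}\label{prop:recipe}
Suppose that $\tau\cong\tau(w,a)$ with $(w,a)$ good, and that $\lambda\in X_1^f$. The following are equivalent.
\begin{enumerate}
\item $F(\lambda)\in\Rext(\JH(\overline{V(\tau)}))$.
\item $\Omega_\lambda$ meets $a+(q-w)X$.
\item $F(\lambda)\in W^\uparrow(\tau)$.
\end{enumerate}
\end{prop}

\begin{proof}
The projective module $P(\lambda)$ lifts to characteristic zero. The character $\Phi$ of the lift vanishes off the semisimple classes, as does the Steinberg character. So by prop.~\ref{prop:P} and~(c),
\[
 \Phi=\frac1{n!}\sum_{w'\in W}\ \sum_{y\in\Omega_\lambda}t_\lambda(y)R_{w'}(y),
\]
with all coefficients positive. By projectivity, (1) holds if and only if $\langle\Phi,V(\tau)\rangle>0$. By (a), (b) and the $W$-stability of $\Omega_\lambda$, this is equivalent to~(2). By~\eqref{eq:shift}, (2) implies~(3).

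Suppose (3), say $\tau\cong\tau(w',y)$ with $y\in\Omega_\lambda$. The pair $(w',y)$ need not be good, but (a) still gives $\langle\Phi,R_{w'}(y)\rangle>0$. So $\Phi$ contains an irreducible character occurring in $R_{w'}(y)$. By (d) this character occurs in $V(\tau)$. As $\Phi$ and $V(\tau)$ are genuine, $\langle\Phi,V(\tau)\rangle>0$.
\end{proof}

\section{The closure property of Gee}\label{sec:gee}

Theorem~\ref{thm:recipe}(2) is the case $\lambda\in X_1^f$ of the next result.

\begin{prop}
Suppose that $\lambda\in X_+^f$ and $\lambda'\in X_1^f$, and that $F(\lambda')$ is a constituent of $W(\lambda)$ as a representation of~$\Gamma$. Then $\TT(\lambda')\subseteq\TT(\lambda)$.
\end{prop}

\begin{proof}
We use induction on $h(\lambda)=\sum_j\sum_{\alpha>0}\langle\lambda_j,\alpha\dual\rangle$. By the strong linkage principle, $F(\lambda')$ is a constituent of some $F(\xi)$ with $\xi_j+\eta\uparrow\lambda_j+\eta$ for all~$j$. Then $\TT(\xi)\subseteq\TT(\lambda)$ and $h(\xi)\le h(\lambda)$. If $\xi\in X_1^f$, then $F(\xi)\cong F(\lambda')$ and we are done.

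Otherwise $\xi_j=\xi^0+p\nu$ for some~$j$, with $\xi^0\in X_1$ and $\nu\in X_+$ not central. Let $\xi'$ be the tuple obtained from~$\xi$ by replacing $\xi_j$ with~$\xi^0$, and let $i\in[0,f)$ be congruent to $j+1$ modulo~$f$. By Steinberg's tensor product theorem,
\[
 F(\xi)\cong F(\xi')\otimes F(\nu)^{(i)}
\]
as representations of~$\Gamma$. The character of $W(\xi'_i)\otimes W(\nu)$ is a sum of Weyl characters with highest weights in $X_+\cap(\xi'_i+\Pi(\nu))$. So $F(\lambda')$ is a constituent of $W(\xi'')$, where $\xi''$ is obtained from $\xi'$ by replacing $\xi'_i$ with one of these weights. We have
\[
 h(\xi'')\le h(\xi)-(p-1)\sum_{\alpha>0}\langle\nu,\alpha\dual\rangle<h(\lambda),
\]
so $\TT(\lambda')\subseteq\TT(\xi'')$ by induction.

By lemmas~\ref{lm:smallest} and~\ref{lm:sums}(1), $\Omega(\xi''_i+\eta)\subseteq\Omega(\xi'_i+\eta)+\Pi(\nu)$. Hence any element of $\TT(\xi'')$ has the form $\tau(w,y+p^i\varepsilon)$ with $y\in\Omega_{\xi'}$ and $\varepsilon\in\Pi(\nu)$. Put $\varepsilon'=\varepsilon$ if $j<f-1$, and $\varepsilon'=w^{-1}\varepsilon$ if $j=f-1$. Using~\eqref{eq:shift} in the second case,
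\[
 \tau(w,y+p^i\varepsilon)\cong\tau(w,y+p^{j+1}\varepsilon').
\]
By lemma~\ref{lm:sums}(2), $y+p^{j+1}\varepsilon'\in\Omega_\xi$. Thus $\TT(\xi'')\subseteq\TT(\xi)\subseteq\TT(\lambda)$.
\end{proof}

\section{Equivariant multiplicities of crystalline deformation rings}\label{sec:mult}

\emph{From now on $p$ is odd.} Let $(K_v)_{v\in S}$ be a finite family of finite extensions of~$\qp$, and let $J$ be the disjoint union of their sets of embeddings into~$\qpb$. Let $\OO$ be the ring of integers of a sufficiently large finite extension of~$\qp$, with uniformiser~$\varpi$ and residue field~$\F$. Fix diagonal representations $\rb_v:G_{K_v}\to T(\F)$ with $\rb_v|_{I_{K_v}}=\bigoplus_i\omega_{K_v}^{a_{v,i}}$.

For $\lambda\in X_+^J$ let $R^\lambda$ be the reduced, $\OO$-flat quotient of the framed deformation ring of $\rb=(\rb_v)$ that parameterises crystalline lifts with Hodge--Tate weights $\lambda_\kappa+\eta$. By Kisin~\cite{Ki}, $R^\lambda[1/p]$ is either zero or regular and equidimensional of dimension
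\[
 D=n^2\,\#S+\tfrac12n(n-1)\,\#J.
\]
Its tangent space at a closed point~$\rho$ is the space $Z^1_f(\ad\rho)$ of crystalline cocycles.

\subsection{The grading}
Choose finitely many topological generators $g$ of each $G_{K_v}$. Let $P$ be the power series ring over~$\OO$ whose variables are the matrix entries of the $\rho_v(g)$ minus the Teichm\"uller lifts of those of the $\rb_v(g)$. Then $R^\lambda=P/I^\lambda$.

Give the $(i,l)$-entries at~$v$ the degree $\epsilon_i-\epsilon_l$ in the $v$-th factor of $Y=X^S$. Let $z_1,\dots,z_N$ be the off-diagonal variables, with degrees $\alpha_1,\dots,\alpha_N$, and let $P_0$ be the power series ring in the diagonal ones. Thus $P=P_0[[z]]$. An ideal is \emph{homogeneous} if it contains the homogeneous components of each of its elements.

\begin{lm}\label{lm:hom}
The ideal $I^\lambda$ is homogeneous. If $I$ is any homogeneous ideal, then the associated primes of $P/I$ are homogeneous, and $P/I$ has a finite filtration by homogeneous ideals whose successive quotients are degree shifts of rings $P/\pp$, with $\pp\supseteq I$ a homogeneous prime.
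\end{lm}

\begin{proof}
The group $T(\fpb)^S$ acts on $P'=P\mathbin{\widehat\otimes}_{W(\F)}W(\fpb)$ through conjugation by Teichm\"uller lifts. Modulo a power of the maximal ideal only finitely many degrees occur, and they are separated by a finite subgroup of order prime to~$p$. As ideals are closed, an ideal of $P'$ is homogeneous if and only if it is stable under this group.

Conjugation preserves the crystalline condition, so $I^\lambda$ is homogeneous. The group is divisible, so it fixes each of the finitely many associated primes of $P'/IP'$. Their contractions are the associated primes of $P/I$.

Finally, let $\pp$ be maximal among the associated primes of $P/I$. The elements of $P/I$ killed by~$\pp$ form a non-zero homogeneous ideal, and any non-zero homogeneous element of it has annihilator~$\pp$. Noetherian induction gives the filtration.
\end{proof}

\subsection{The fixed locus}
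Put $r=n\,\#S$. Twisting the $r$ diagonal characters of~$\rb$ by universal unramified characters defines a surjection $P_0\to\F[[t_1,\dots,t_r]]$. Let $\qq$ be its kernel.

Let $\Sigma(\lambda)$ be the set of $\sigma=(\sigma_\kappa)\in W^J$ such that for every~$v$,
\begin{equation}\label{eq:cong}
 \sum_{\kappa:K_v\to\qpb}p^{j(\kappa)}\sigma_\kappa(\lambda_\kappa+\eta)\equiv a_v\pmod{(q_v-1)X}.
\end{equation}
This is precisely the condition for~$\rb$ to have a diagonal crystalline lift with ordered weights $\sigma_\kappa(\lambda_\kappa+\eta)$. Such a lift is unique up to unramified twists of its diagonal entries. The universal twist defines a surjection $P_0\to\OO[[t_1,\dots,t_r]]$. Its kernel $\qq_\sigma$ satisfies $(\qq_\sigma,\varpi)=\qq$.

\begin{lm}\label{lm:fixed}
As a subset of $\Spec P_0$, the scheme $\Spec R^\lambda/(z)$ has generic fibre $\coprod_{\sigma\in\Sigma(\lambda)}V(\qq_\sigma)[1/p]$, and its special fibre is contained in $V(\qq)$.
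\end{lm}

\begin{proof}
The closed points of the generic fibre are the diagonal crystalline lifts of weights $\lambda_\kappa+\eta$. As the generic fibre is Jacobson, this proves the first assertion.

The kernels of the $\qpb$-points of $R^\lambda$ have zero intersection. By Chevalley's lemma, every Artinian quotient of $R^\lambda$ is therefore a quotient of a finite flat $\OO$-algebra over which the universal lift is a lattice in a crystalline representation, with weights in a fixed range. By the ramification bound of Caruso and Liu~\cite{CL}, there is an upper ramification subgroup that acts trivially on all quotients of such lattices that are killed by~$p$. It thus acts trivially on the universal lift over $R^\lambda/\varpi$.

By class field theory, the diagonal characters over $R^\lambda/(z,\varpi)$ have finite order on inertia. Over a reduced quotient this order is prime to~$p$, so on inertia they agree with the characters of~$\rb$. This proves the second assertion.
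\end{proof}

\subsection{Multiplicities}
Let $M$ be a quotient of two homogeneous ideals of~$P$. The Koszul homology groups $H_i(z;M)$ are finite $Y$-graded $P_0$-modules. Suppose that $\mathfrak r$ is a prime of $P_0$ at which $M/(z)M$ has finite length. Define
\[
 \chi_{\mathfrak r}(M)=\sum_i(-1)^i\ch_{\mathfrak r}H_i(z;M)\in\Z[Y],
\]
where $\ch_{\mathfrak r}$ records the lengths at~$\mathfrak r$ of the homogeneous components. This is additive in short exact sequences.

Filter the Koszul complex by powers of~$(z)$. All sufficiently deep steps of the filtration are acyclic \cite[IV.A.3]{Se}, so
\begin{equation}\label{eq:hilbert}
 \chi_{\mathfrak r}(M)=\Big(\prod_{i=1}^N(1-s[\alpha_i])\cdot\sum_{l\ge0}s^l\ch_{\mathfrak r}\gr^l_{(z)}M\Big)\Big|_{s=1},
\end{equation}
the expression in brackets being a polynomial in~$s$.

Let $\II$ be the augmentation ideal of $\Z[Y]$, so that $\II^c/\II^{c+1}=\Sym^cY$.

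\begin{lm}\label{lm:order}
Suppose that $\pp\supseteq(I^\lambda,\varpi)$ is a homogeneous prime and $\dim P/\pp=d$. Then $\chi_\qq(P/\pp)\in\II^{N-d+r}$.
\end{lm}

\begin{proof}
By lemma~\ref{lm:fixed}, $\chi_\qq(P/\pp)$ is defined, and the $d$-dimensional ring $\gr_{(z)}(P/\pp)$ is killed by a power of~$\qq$. Its localisation at~$\qq$ has a finite filtration by $\Z\times Y$-graded modules over $k(\qq)[z]$, where $k(\qq)$ is the residue field. Since $\dim P_0/\qq=r$, the dimension formula shows that these modules have dimension at most $d-r$.

Passing to initial modules preserves the Hilbert series. So the series in~\eqref{eq:hilbert} is a sum of shifts of the Hilbert series of rings $k(\qq)[z]/(z_i:i\in B)$ with $\#B\ge N-d+r$. Such a ring contributes $\prod_{i\in B}(1-[\alpha_i])$.
\end{proof}

Put $c=N-D+r$. For a prime $\pp$ as in the lemma with $\dim P/\pp=D$, define
\[
 \mathbf e(\pp)=\chi_\qq(P/\pp)\bmod\II^{c+1}\ \in\Sym^cY.
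\]
This depends only on~$\pp$, and not on~$\lambda$. Extend $\mathbf e$ linearly to the group of $D$-dimensional cycles on $\Spec P$ generated by these primes, for all~$\lambda$.

\begin{prop}\label{prop:local}
There is a non-zero element $\Lambda$ of the fraction field of $\Sym Y$, independent of~$\lambda$, with the following property. If $A$ is the quotient of $R^\lambda$ by a minimal prime, then the cycle of $A/\varpi$ satisfies
\[
 \mathbf e\big([A/\varpi]\big)=\Lambda\cdot\sum_{\substack{\sigma\in\Sigma(\lambda)\\V(\qq_\sigma)\subseteq\Spec A}}\ \prod_{\kappa\in J}\sgn(\sigma_\kappa).
\]
Moreover, each $V(\qq_\sigma)$ lies on exactly one irreducible component of $\Spec R^\lambda$.
\end{prop}

\begin{proof}
As $R^\lambda[1/p]$ is regular, its irreducible components are disjoint. So $V(\qq_\sigma)[1/p]$ lies on one of them and meets no other.

By lemma~\ref{lm:hom}, $A$ is the quotient of $P$ by a homogeneous ideal. Apply the same lemma to $A/\varpi$. By lemma~\ref{lm:order}, the primes of dimension less than~$D$ contribute to $\chi_\qq(A/\varpi)$ only in $\II^{c+1}$. Degree shifts act trivially on $\II^c/\II^{c+1}$. Hence $\mathbf e([A/\varpi])$ is the class of $\chi_\qq(A/\varpi)$.

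Let $H$ be a homogeneous component of some $H_i(z;A)$. By lemma~\ref{lm:fixed}, $H_\qq$ has a finite filtration whose quotients are $k(\qq)$ or the discrete valuation rings $(P_0/\qq_\sigma)_\qq$, which have uniformiser~$\varpi$. It follows that
\[
 \operatorname{length}_\qq(H/\varpi)-\operatorname{length}_\qq(H[\varpi])=\sum_\sigma\operatorname{length}_{\qq_\sigma}(H).
\]
The long exact sequence for $0\to A\xrightarrow{\varpi}A\to A/\varpi\to0$ therefore gives
\begin{equation}\label{eq:special}
 \chi_\qq(A/\varpi)=\sum_{V(\qq_\sigma)\subseteq\Spec A}\chi_{\qq_\sigma}(A).
\end{equation}

To compute a term on the right, choose a closed point of $V(\qq_\sigma)[1/p]$, with $v$-component $\bigoplus_i\psi_i$, and put $y_\kappa=\sigma_\kappa(\lambda_\kappa+\eta)$. The dimension formula of Bloch and Kato~\cite{BK} gives
\[
 \dim Z^1_f(G_{K_v},\psi_i\psi_l^{-1})=1+\#\{\kappa:K_v\to\qpb\ :\ y_{\kappa,i}>y_{\kappa,l}\}.
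\]
The terms with $i=l$ show that $A/(z)$ has an $r$-dimensional tangent space at this point. So near this point it is regular and equal to $P_0/\qq_\sigma$.

Consequently $(\gr_{(z)}A)_{\qq_\sigma}$ is a polynomial ring over $k(\qq_\sigma)$. The terms with $i\ne l$ give the degrees of its variables. They consist of one copy of~$R$ for each $v\in S$ and one copy of $\sigma_\kappa R^+$ for each $\kappa\in J$, placed in the appropriate factor of~$Y$. Call this multiset $B_\sigma$. It has $D-r$ elements and is contained in the multiset of the~$\alpha_i$. By~\eqref{eq:hilbert},
\[
 \chi_{\qq_\sigma}(A)=\prod_{i=1}^N(1-[\alpha_i])\Big/\prod_{\beta\in B_\sigma}(1-[\beta]).
\]
Its class in $\Sym^cY$ is $(-1)^c\prod_i\alpha_i\big/\prod_{\beta\in B_\sigma}\beta$. Since
\[
 \prod_{\alpha\in\sigma_\kappa R^+}\alpha=\sgn(\sigma_\kappa)\prod_{\alpha\in R^+}\alpha,
\]
this is $\prod_\kappa\sgn(\sigma_\kappa)$ times a non-zero element $\Lambda$ that depends on neither $\lambda$ nor~$\sigma$. Now use~\eqref{eq:special}.
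\end{proof}

\section{Modularity of Serre weights}\label{sec:mod}

\subsection{Patching}\label{sub:patching}
Let $U=\prod_v\GL_n(\OO_{K_v})$. For $\lambda\in X_+^J$ let $V_\lambda$ be a $U$-stable $\OO$-lattice in the algebraic representation of highest weight~$\lambda$.

\begin{df}\label{df:patching}
A \emph{patching functor} for $\rb$ is an exact $\OO$-linear functor $M_\infty$ from continuous representations of~$U$ on finite $\OO$-modules to finite $P[[x_1,\dots,x_h]]$-modules, for some~$h$, such that the following hold for some integer $m>0$ and all~$\lambda$.
\begin{enumerate}
\item $M_\infty(V_\lambda)$ is a module over $R^\lambda[[x_1,\dots,x_h]]$, and its rank at each generic point is $0$ or~$m$.
\item The rank is $m$ on every component that contains a $\qpb$-point which is a direct sum of characters at each~$v$.
\end{enumerate}
\end{df}

Such functors arise as follows. Suppose that $p>2(n+1)$. Let $L$ be an imaginary CM field, unramified over $L^+$ at all finite places and split at those above~$p$. Let $G$ be a rank~$n$ unitary group for $L/L^+$ that is compact at infinity and quasi-split at all finite places. Let $\bar r:G_L\to\GL_n(\F)$ be a representation such that:
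\begin{itemize}
\item $\bar r$ is unramified outside~$p$;
\item $\bar r|_{G_{L(\zeta_p)}}$ is absolutely irreducible, and $\zeta_p$ is not in the field cut out by $\ad\bar r$;
\item $\bar r$ is the reduction of a representation that is attached to an automorphic representation of~$G$ and is potentially diagonalisable above~$p$.
\end{itemize}
Take for $S$ one place of~$L$ above each $p$-adic place of~$L^+$, and $\rb_v=\bar r|_{G_{L_v}}$. As in \cite[\S4]{EG}, choose a level that is hyperspecial away from one auxiliary place. We call $\bar r$ \emph{modular of weight~$F$} if it occurs in the algebraic modular forms on~$G$ of this level and of weight~$F$.

The Taylor--Wiles--Kisin method then provides a patching functor such that $M_\infty(F)\ne0$ if and only if $\bar r$ is modular of weight~$F$. See \cite[\S4]{EG}, and \cite[\S3]{GHS} or \cite[\S6.2 and app.~A]{LLLM} for the functorial formulation. Property~(2) is the existence of automorphic lifts on prescribed potentially diagonalisable components \cite[thm.~4.4.1]{BLGGT}.

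\subsection{Sums of characters}
Theorem~\ref{thm:main} is thus a special case of the following.

\begin{thm}\label{thm:patched}
Suppose that $\rb$ is as in section~\ref{sec:mult} and that $M_\infty$ is a patching functor for~$\rb$. If $F=\bigotimes_vF_v$ is a Serre weight with $\prod_vm_{K_v}(a_v,F_v)\ne0$, then $M_\infty(F)\ne0$.
\end{thm}

\begin{proof}
Let $\mathbf m$ be the additive function on the Grothendieck group of mod~$p$ representations of~$U$ with $\mathbf m(\bigotimes V_v)=\prod_vm_{K_v}(a_v,V_v)$. By the Weyl character formula,
\[
 \prod_{\kappa:K_v\to\qpb}\ch W(\lambda_\kappa)^{(j(\kappa))}\cdot\Delta_{K_v}
 =\prod_{\kappa:K_v\to\qpb}\ \sum_{\sigma\in W}\sgn(\sigma)\big[p^{j(\kappa)}\sigma(\lambda_\kappa+\eta)\big].
\]
Comparing with~\eqref{eq:cong}, we find
\[
 \mathbf m(V_\lambda/\varpi)=\sum_{\sigma\in\Sigma(\lambda)}\prod_\kappa\sgn(\sigma_\kappa).
\]

Every Serre weight is a constituent of some $V_\lambda/\varpi$. So for each mod~$p$ representation~$V$, the module $M_\infty(V)$ has dimension at most $D+h$. The components of dimension $D+h$ of its support are pulled back from components of the schemes $\Spec R^\lambda/\varpi$. Let $Z(V)$ be the corresponding $D$-dimensional cycle on $\Spec P$. It is additive in~$V$.

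By exactness, $M_\infty(V_\lambda)$ has no $\varpi$-torsion and its reduction is $M_\infty(V_\lambda/\varpi)$. Hence
\[
 Z(V_\lambda/\varpi)=m\sum_A[A/\varpi],
\]
where $A$ runs through the components of $R^\lambda$ on which the rank is non-zero. By def.~\ref{df:patching}(2), these include every component that contains some $V(\qq_\sigma)$. Proposition~\ref{prop:local} now gives
\begin{equation}\label{eq:formula}
 \mathbf e(Z(V))=m\,\Lambda\,\mathbf m(V)
\end{equation}
for $V=V_\lambda/\varpi$. These classes generate the Grothendieck group, because the character of each simple $\GL_n$-module is an integral combination of Weyl characters. So~\eqref{eq:formula} holds for all~$V$. For $V=F$ its right-hand side is non-zero, and therefore $Z(F)\ne0$.
\end{proof}

\subsection{The generic case}

\begin{proof}[Proof of cor.~\ref{cor:generic}]
If $\bigotimes F_v$ is modular, then $R^\lambda\ne0$ for its highest weight~$\lambda$, and thm.~\ref{thm:bgk} applies.

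For the converse fix~$v$ and drop it from the notation. Suppose that $F(\lambda)\in W^\uparrow(\tau(1,a))$. By thm.~\ref{thm:main} it suffices to show that $m_K(a,F(\lambda))\ne0$. By prop.~\ref{prop:recipe} there are $y_j\in\Omega(\lambda_j+\eta)$ with
\[
 \sum_jp^jy_j\equiv a\pmod{(q-1)X}.
\]
We claim that the tuple $(y_j)$ is unique, and that each $\lambda_j+\eta$ has entries that are distinct modulo~$p$.

Let $(y'_j)$ be another such tuple, possibly the same. The entries of $y_j$ and $y'_j$ lie between the extreme entries of $\lambda_j+\eta$, so any two of them differ by at most $(n-1)p$. Note that genericity forces $p>2n$.

Suppose that $y_{j,i}\equiv y'_{j,l}\pmod p$ with $i\ne l$. Reading first indices modulo~$f$, put
\[
 u=\sum_{k=0}^{f-1}p^k(y_{j+k,i}-y'_{j+k,l}).
\]
Then $p\mid u$, $|u|<n(q-1)$, and $p^ju\equiv a_i-a_l\pmod{q-1}$. The least non-negative residue of~$u$ modulo $q-1$ is $u-b(q-1)$ with $-n\le b<n$, and its last digit is congruent to~$b$ modulo~$p$. But multiplication by~$p$ permutes digits cyclically, so this digit lies in $[n,p-1-n]$. This is a contradiction.

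Modulo~$p$, both $y_j$ and $y'_j$ are permutations of $\lambda_j+\eta$. It follows that the entries of $\lambda_j+\eta$ are distinct modulo~$p$, and that $y_j-y'_j=pz_j$ with $|z_{j,i}|\le n-1$. Each coordinate of $\sum p^jz_j$ is divisible by $q-1$ and smaller than $q-1$ in absolute value, so it vanishes. As $|z_{j,i}|<p$, all $z_j$ are zero. This proves the claim.

By the strong linkage principle, $\ch F(\lambda_j)\cdot\Delta$ is supported on $\Omega(\lambda_j+\eta)$. Since $\lambda_j$ lies on no wall, Lusztig's character formula applies (see \cite[II.C]{Ja}; it holds for large~$p$ by~\cite{AJS}). It expresses the coefficient at each point of $\Omega(\lambda_j+\eta)$, up to sign, as the value at~$1$ of a Kazhdan--Lusztig polynomial. This value is positive, because on dominant alcoves the order $\uparrow$ agrees with the Bruhat order \cite[\S2]{BGK}. By uniqueness, $m_K(a,F(\lambda))$ is the product over~$j$ of the coefficients at~$y_j$, and so it is non-zero.
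\end{proof}

\subsection{Higher niveau}
Let $K$ be arbitrary and $\lambda\in X_1^f$. Write $\ch F(\lambda)\cdot\Delta_K=\sum_y\gamma(y)[y]$ in $\Z[X]$. For $(w,a)\in W\times X$ put
\[
 m_K(w,a,F(\lambda))=\sum_{\nu\in X}\gamma(a+(q-w)\nu).
\]
For $w=1$ this is $m_K(a,F(\lambda))$. Let $F_d=\bigotimes_{k=0}^{d-1}F(\lambda)^{(fk)}$, a Serre weight for~$K_d$.

\begin{prop}\label{prop:bc}
Suppose that $\rb:G_K\to\GL_n(\F)$ is semisimple with $\rb|_{I_K}\cong\tau(w,a)$, and that $m_K(w,a,F(\lambda))\ne0$. Then for infinitely many~$d$, the representation $\rb|_{G_{K_d}}$ is a sum of characters whose exponent $a_d$ satisfies $m_{K_d}(a_d,F_d)\ne0$. In particular, thm.~\ref{thm:patched} applies to $\rb|_{G_{K_d}}$ and~$F_d$.
\end{prop}

\begin{proof}
Choose $d_0$ such that $w^{d_0}=1$ and $\rb|_{G_{K_{d_0}}}$ is a sum of characters, enlarging~$\F$ if necessary. For $d_0\mid d$ we may take $a_d=\sum_{k<d}q^kw^{-k}a$.

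Let $C$ bound the supremum norm of $y-a$ on the support of~$\gamma$. Let $\mathsf A$ be the finite matrix with entries
\[
 \mathsf A_{\nu,\nu'}=\gamma(a+q\nu-w\nu'),\qquad\|\nu\|,\|\nu'\|\le C.
\]
If $\gamma(a+q\nu-w\nu')\ne0$, then $q\|\nu\|\le\|\nu'\|+C$. So the bound on norms is automatic along periodic sequences. Thus $\tr\mathsf A=m_K(w,a,F(\lambda))$, and
\[
 \tr\mathsf A^d=\sum_{(\nu_k)\in X^{\Z/d}}\ \prod_k\gamma(a+q\nu_k-w\nu_{k-1}).
\]

Put $\nu'_k=w^{-k}\nu_k$ and $y_k=w^{-k}a+q\nu'_k-\nu'_{k-1}$. The map $(\nu'_k)\mapsto(q\nu'_k-\nu'_{k-1})$ is injective on $X^{\Z/d}$, with cokernel of order $(q^d-1)^n$. Its image is killed by the surjection $(z_k)\mapsto\sum q^kz_k\in X/(q^d-1)X$, so it is the kernel of that surjection. Therefore $(y_k)$ runs exactly once through the tuples with $\sum q^ky_k\equiv a_d$ modulo $q^d-1$. As $\gamma(\sigma y)=\sgn(\sigma)^{ef}\gamma(y)$, we get
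\[
 \tr\mathsf A^d=\pm m_{K_d}(a_d,F_d).
\]
By hypothesis $\tr\mathsf A\ne0$, so $\mathsf A^{d_0}$ is not nilpotent. Hence infinitely many of its powers have non-zero trace.
\end{proof}

\begin{rk}\label{rk:notsharp}
The criterion is not necessary. For $K=\qp$, $n=2$ and $a=0$, the weight $F(p-2,0)$ is modular~\cite{GLS}, but the two terms of $m_K(a,F(p-2,0))$ cancel. Here base change removes the cancellation, since the coefficient over $K_2$ equals~$2$.

Base change does not always help. Take $K=\qp$, $n=3$, $p\ge5$ and $a=(1,1,1)$. The Steinberg weight belongs to $W^\uparrow(\tau(1,a))$, because $(p,p,p)\uparrow(2p,p,0)$. But $\gamma$ is supported on the orbit of $(2p,p,0)$, and comparing digits shows that the coefficient vanishes over every~$K_d$.
\end{rk}

\section{Weights for Hilbert modular forms}\label{sec:hilb}

Suppose that $n=2$ and that $K$ is unramified. If $\lambda_j=(b_j+m_j,b_j)$ is restricted, the entries of $\lambda_j+\eta$ differ by $m_j+1\le p$. Its $W$-orbit is then saturated, so
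\[
 \Omega(\lambda_j+\eta)=\{(b_j+m_j+1,\,b_j),\ (b_j,\,b_j+m_j+1)\}.
\]
An element of $\Omega_\lambda$ is therefore specified by a subset of $\Z/f$. For $w=1$ and $w=w_0$, condition~(2) of prop.~\ref{prop:recipe} becomes the niveau~1 and the niveau~2 condition of Buzzard, Diamond, and Jarvis~\cite{BDJ}, respectively. Hence for tame~$\tau$ their weight set is $\Rext(\JH(\overline{V(\tau)}))$.

A multi-valued operator with this property was constructed in \cite[\S11]{He} by a combinatorial analysis of digits. Definition~\ref{df:rext} gives one in every dimension, namely the relation that records which Serre weights lie in the head of the projective $\GL_n(\fq)$-module $P(\lambda)$.

\end{document}
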